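\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}

\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\J}{\mathbb{J}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\g}{\gamma}
\newcommand{\eps}{\varepsilon}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\tV}{\widetilde V}
\newcommand{\ws}{\mathfrak{w}}
\newcommand{\kl}{\mathfrak{d}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\Var}{Var}
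\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\dist}{dist}

\title{An isomorphism theorem for random spectral measures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We consider CMV matrices and Schr\"odinger operators whose coefficients are independent and of size $n^{-1/2}$. Throughout the subcritical phase, we couple the spectral measure with a Gaussian multiplicative chaos so that the two are almost surely mutually absolutely continuous. (For Schr\"odinger operators, positive and negative energies are treated separately.) The coefficients need only have $2+\delta$ moments. Thus, up to unitary equivalence, the law of the operator depends on the disorder only through its variance. This answers a question of Lambert and Najnudel.
\end{abstract}

\section{Introduction}

\subsection{Model}

We study a family of coupled walks in the complex plane, indexed by an angle $x$. They start from $u_0(x)=1$ and move by $u_n(x)=T_n(x)u_{n-1}(x)$, where the $T_n(x)$ are independent $\R$-linear maps of $\C$ with determinant one. There are two cases, and each describes a classical random operator.

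In the \emph{unitary case}, we are given independent variables $(\alpha_n)_{n\ge0}$ in the open unit disc, and
\[
T_n(x)z=\frac{z-\alpha_{n-1}e^{inx}\bar z}{\sqrt{1-|\alpha_{n-1}|^2}} .
\]
This is the Szeg\H{o} recursion for the measure $\mu$ on $\T=\R/2\pi\mathbb Z$ with Verblunsky coefficients $(\alpha_n)$, that is, the spectral measure of the corresponding CMV matrix. We assume that for some $\g\in(0,1)$ and $\delta>0$,
\begin{equation}\label{eq:hyp}
\E\alpha_n=\E\alpha_n^2=0,\qquad \E|\alpha_n|^2=\frac{\g^2}{n}+O(n^{-1-\delta}),\qquad \E|\alpha_n|^{2+\delta}=O(n^{-1-\delta/2}).
\end{equation}
We write $\xi_n=-\sqrt n\,\alpha_{n-1}/\g$ and $\J=\T$.

In the \emph{Schr\"odinger case}, $\mu$ is the spectral measure at site $1$ of
\[
(H\psi)_n=\psi_{n+1}+\psi_{n-1}+\frac{\lambda\xi_n}{\sqrt n}\psi_n,\qquad n\ge1,\quad\psi_0=0 .
\]
Here $0<\lambda<2$, and the $\xi_n$ are independent, real and centered, with variance one and $\sup_n\E|\xi_n|^{2+\delta}<\infty$. Random signs are an example. We parametrize energies by $E=2\cos(x/2)$. If $H\psi=E\psi$ and $\psi_1=1$, then $u_n=e^{inx/2}(\psi_{n+1}-e^{ix/2}\psi_n)$ is the walk with
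\[
T_n(x)z=z+\frac{i\g(x)\xi_n}{\sqrt n}\,(e^{inx}\bar z-z),\qquad \g(x)=\frac{\lambda}{\sqrt{4-E^2}} .
\]
We let $\J=\{x\in(0,\pi):\g(x)<1\}$, which corresponds to $0<E<\sqrt{4-\lambda^2}$, and we view this part of $\mu$ as a measure on $\J$.

For a typical angle the walk escapes to infinity. The measure $\mu$ lives on exceptional angles, for which the walk tends to zero. Our goal is to identify $\mu$ up to mutual absolute continuity, which is the same as identifying the operator up to unitary equivalence.

\subsection{Notation and result}

\begin{itemize}
\item The pairing $\langle\cdot,\cdot\rangle$ and convolutions on $\T$ refer to $dx/2\pi$. We let $\rho_n\ge0$ be a fixed smooth even bump, rescaled to have support $[-1/n,1/n]$ and mass one.
\item $G$ is the centered Gaussian field on $\T$ with covariance $-2\log|e^{ix}-e^{iy}|$. Its Gaussian multiplicative chaos \cite{Kahane,Shamov} is the measure on $\J$ given by
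\[
M(dx)=\lim_{n\to\infty}\exp\Big(\g(x)\,\rho_n*G(x)-\tfrac12\g(x)^2\Var\rho_n*G(x)\Big)dx .
\]
\item We write $T_{m,n}=T_n\cdots T_{m+1}$ and $w_n=|u_n|^{-2}$. The midpoint of an arc $I$ is $x_I$.
\end{itemize}

\begin{thm}\label{th:main}
In both cases, the coefficients and the field $G$ can be defined on one probability space in such a way that, almost surely, $\mu$ and $M$ are mutually absolutely continuous on $\J$.
\end{thm}

\begin{cor}\label{cor}
Any two CMV matrices satisfying \eqref{eq:hyp} with the same $\g$ can be coupled to be almost surely unitarily equivalent, and their powers almost surely tend weakly to zero. Any two Schr\"odinger operators as above with the same $\lambda$ can be coupled so that their spectral parts in $(0,\sqrt{4-\lambda^2})$ are almost surely unitarily equivalent.
\end{cor}

\begin{proof}
Couple the two operators with the same $G$. Both have a cyclic vector, so both are equivalent to the same multiplication operator on $L^2(M)$. For constant $\g<1$, the Fourier coefficients of $M$ tend to zero almost surely \cite[Theorem 1.1]{GV}. This property passes to every measure that is absolutely continuous with respect to $M$.
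\end{proof}

Negative energies follow by changing $\xi$ into $-\xi$. The energies $E$ and $-E$ are driven by the same Fourier mode of the disorder, and we make no claim about the joint law of the two halves. The critical value $\g=1$ is not covered.

From now on, the letters $c,C$ denote positive constants that may change from line to line. When they occur in an exponent they never depend on the small parameter $\eps$ introduced in Section \ref{sec:typical}. We omit integer parts. Except when they index single steps, the times $m,n$ are powers of two.

\subsection{Motivation from Random Matrix Theory}

Normand and Vir\'ag \cite{NV} set out to understand the fine structure of the spectral measure of circular ensembles. They dropped the nonlinear term from the Szeg\H{o} recursion, which turns $\log u_n$ into a random trigonometric sum. For such sums with i.i.d.\ steps they computed the dimension of the exceptional angles, first for Gaussian steps and then, by an invariance principle, for general ones.

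The exactly solvable case of the full problem is now understood. By Killip and Nenciu \cite{KN}, the circular $\beta$-ensemble has independent, rotation invariant Verblunsky coefficients with
\begin{equation}\label{eq:cbe}
\P(|\alpha_{n-1}|^2>r)=(1-r)^{n/\g^2},\qquad \g^2=2/\beta .
\end{equation}
Answering a question of Vir\'ag, Chhaibi and Najnudel \cite{CN} proved that $\mu$ then has the law of $M/M(\T)$. Lambert and Najnudel \cite{LN} gave another proof. For other coefficients this identity is not expected to hold, and they asked \cite[Remark 3]{LN} whether $\mu$ is still absolutely continuous with respect to a chaos. Theorem \ref{th:main} shows that it is, for all $\beta>2$ and even without rotation invariance. The Schr\"odinger model is that of Kiselev, Last and Simon \cite{KLS}, who found the local dimension $1-\g^2$ and the transition to point spectrum at $\g=1$.

For \emph{linear} random series there are theorems of the same form. Saksman and Webb \cite{SW} treated the random Euler product; see \cite{HKK} for a recent extension. Non-Gaussian Fourier series were treated by Kim and Kriechbaum \cite{KK} in part of the subcritical phase, and by Basu Roy Chowdhury and Ganguly \cite{BG} in all of it. From the last two papers we take the idea of coupling only near thick points, by a high-dimensional central limit theorem.

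In the linear case, an error made at one scale stays at that scale. Here this fails. At the angles that carry $\mu$, the walk follows the repelling direction of the transfer matrices, so every error is eventually amplified to order one. This is the familiar instability of singular spectra under rank one perturbations. We therefore do not try to keep two recursions close forever, and we obtain the coupling from an entropy argument instead.

\section{Techniques}

\subsection{Outline of the article}

Section \ref{sec:transfer} compares the transfer matrices, over a short range of scales and on a sparse set of angles, with those of independent circular ensembles. In Section \ref{sec:measure} we define a field $X$ as the limit of a rescaled and recentered $\log w_n$. We show that $\mu$ is related to $X$ in the same way as $M$ is related to $G$. It is then enough to make $X-G$ bounded at the typical points of both measures.

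This is done in Section \ref{sec:coupling}. The wavelet coefficients of $X$ are indexed by a binary tree, and about $2^{(1-\g^2)k}$ vertices of level $k$ matter. Since this number grows exponentially, the remote past of the recursion carries a negligible amount of information, however much it is amplified. A comparison over a short range of scales therefore bounds the relative entropy of \emph{all} the relevant coefficients up to level $k$. Talagrand's inequality turns these bounds into one coupling that works for every $k$. The scheme is in the spirit of Ornstein's finitely determined processes \cite{Ornstein}.

\subsection{The Gaussian field}

A dyadic arc $I$ has level $j$ if its length is $2\pi2^{-j}$. Let $\{1\}\cup\{\psi_I\}$ be the periodic Meyer wavelet basis \cite{Meyer}. At level $j$, $\psi_I$ is a real trigonometric polynomial with frequencies $2^j/3\le|l|\le2^{j+2}/3$. Define $e_I$ and $f_I$ by multiplying its $l$-th Fourier coefficient by $|l|^{-1/2}$ and $|l|^{1/2}$ respectively. For every $A$,
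\begin{equation}\label{eq:wavelet}
|e_I(x)|+2^{-j}|e_I'(x)|+2^{-j}|f_I(x)|\le C_A\big(1+2^j\dist(x,I)\big)^{-A}.
\end{equation}
Every distribution has the expansion $F=\langle F,1\rangle+\sum_I\langle F,f_I\rangle e_I$, and $G=\sum_IZ_Ie_I$ with independent standard Gaussians $Z_I$. Comparing with Fourier projections, and using \eqref{eq:wavelet}, we get
\begin{equation}\label{eq:var}
\sum_{\operatorname{level}(I)<j}e_I(x)e_I(y)=2j\log2+O(1)\qquad\text{for }|x-y|\le2\pi2^{-j}.
\end{equation}

By a \emph{circular ensemble} with parameter $\g$ we mean the unitary model with coefficients \eqref{eq:cbe}. We need only one exact fact about it \cite{CN}, \cite[Proposition 2 and Section 1.2]{LN}. The logarithms of its reversed monic polynomials converge almost surely, locally uniformly in the disc, to $\g\sum_{l\ge1}g_lz^l/\sqrt l$, with independent standard complex Gaussians $g_l$. Consequently,
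\begin{equation}\label{eq:gauss}
\text{for a circular ensemble, the }\lim_n\langle\g^{-1}\log w_n,f_I\rangle\text{ are independent standard Gaussians.}
\end{equation}

\subsection{An invariance principle}

The next lemma gives a coupling that is good in every direction at once. The proof follows Bonis \cite{Bonis}, and uses the transport of Otto and Villani \cite{OV}.

\begin{lemma}\label{lem:clt}
Let $\xi_1,\dots,\xi_m$ be independent centered vectors in $\R$ or $\R^2$, with identity covariance and $\E|\xi_k|^{2+a}\le C$ for some $a>0$. Let $\Pi_k$ be linear maps into $\R^d$ with $\sum\Pi_k\Pi_k^{\top}=\Id$ and $\|\Pi_k\|^2\le r$. Then $S=\sum\Pi_k\xi_k$ can be coupled with a standard Gaussian vector $Z$ so that
\[
\E\,(v\cdot(S-Z))^2\le Cr^c\qquad\text{for all unit vectors }v .
\]
The constants do not depend on $m$ or $d$.
\end{lemma}

\begin{proof}
We may take $r$ small. Truncate the $\xi_k$ at $K=r^{-1/16}$, then center and normalize them. This costs $CK^{-a}$ in each direction, so we may assume $|\xi_k|\le CK$.

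Let $Z$ be independent of $S$, let $t\ge t_0=r^{1/4}$, and put $Y=S+\sqrt tZ$. Let $\Delta_k=\Pi_k(\xi_k'-\xi_k)$, with independent copies $\xi'_k$. Exchanging $\xi_k$ and $\xi_k'$ shows that $\E[\Delta_k(f(Y)+f(Y+\Delta_k))]=0$ for bounded $f$. Define $R_k$ by
\[
\exp\big(\Delta_k\cdot Z/\sqrt t-|\Delta_k|^2/2t\big)=1+\Delta_k\cdot Z/\sqrt t+R_k .
\]
Absorbing the shift $\Delta_k$ into $Z$ and summing over $k$, we find
\[
\E\Big[S-\frac Z{\sqrt t}\,\Big|\,Y\Big]=\E\Big[\Big(\frac12\sum\Delta_k\Delta_k^{\top}-\Id\Big)\frac Z{\sqrt t}+\frac12\sum\Delta_kR_k\,\Big|\,Y\Big].
\]
We have $|\Delta_k|^2\le CK^2r\le t$ and $\sum\E(v\cdot\Delta_k)^2=2$. So in direction $v$ the first term has second moment at most $CK^2r/t$. For the second term, the average of $R_kR_l$ over $Z$ is $e^s-1-s$ with $s=\Delta_k\cdot\Delta_l/t$. Moreover $\sum_l(\Delta_k\cdot\Delta_l)^2\le CK^2|\Delta_k|^2$. Its second moment is thus at most $CK^4r/t^2$. Both bounds are $O(r^{1/4})$.

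Now set $Y_\varphi=S\cos\varphi+Z\sin\varphi$ for $\varphi_0\le\varphi\le\pi/2$, where $\tan^2\varphi_0=t_0$. The laws of $Y_\varphi$ solve the continuity equation with velocity $\E[\partial_\varphi Y_\varphi\mid Y_\varphi=y]$. This field is uniformly Lipschitz because $S$ is bounded, so its flow transports these laws onto each other. By the above, with $t=\tan^2\varphi$, its component along $v$ has $L^2$ norm $O(r^{1/8})$. The image of $Y_{\varphi_0}$ under the flow at time $\pi/2$ is the required Gaussian vector.
\end{proof}

\subsection{Talagrand's inequality}

For a random vector $V$, let $\ws(V)$ be the infimum of $\E|V-Z|^2$ over all couplings with a standard Gaussian vector $Z$. Let $\kl(V)$ be the relative entropy of its law with respect to that of $Z$. Talagrand's inequality \cite{Talagrand} states that $\ws\le2\kl$. We write $\Ent$ for Shannon entropy.

\begin{lemma}\label{lem:ent}
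\begin{enumerate}[label=(\roman*)]
\item Suppose that $V_i$ has a continuous conditional law given $V_1,\dots,V_{i-1}$, for all $i\ge1$. Let $Z_i$ be the image of $V_i$ under the increasing map sending this law to $\mathcal N(0,1)$. Then the $Z_i$ are independent standard Gaussians, and $\E\sum_{i\le n}(V_i-Z_i)^2\le2\kl(V_1,\dots,V_n)$ for every $n$.
\item Let $Z,Z'$ be independent standard Gaussian vectors, and $\cS$ any random set of coordinates. The vector equal to $Z$ on $\cS$ and to $Z'$ elsewhere has $\ws\le2\Ent(\cS)$.
\item Let the $g_i$ be independent, let the $\cA_i$ be arbitrary discrete variables, and let the vector $V_i$ be a function of $(\cA_i,g_i)$. Then $\ws((V_i)_i)\le2\sum\ws(V_i)+4\sum\Ent(\cA_i)$.
\item Let $V$ be a function of $(g,\cS)$ with $\cS$ discrete, and let $Z'$ be a standard Gaussian vector independent of $g$. If $\tV_i=\sqrt{1-\sigma_i^2}\,V_i+\sigma_iZ'_i$ with $\sigma_i\in[\sigma,1]$, then $\kl(\tV)\le2\Ent(\cS)+\ws(V)/\sigma^2$.
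\end{enumerate}
\end{lemma}

\begin{proof}
(i) This is Talagrand's own argument: apply the one-dimensional inequality to the conditional laws, and use the chain rule.

(ii) Given $\cS$, the pair $(Z,Z')$ has mean relative entropy at most $\Ent(\cS)$. For a fixed set, the mixing operation sends the standard Gaussian law to the standard Gaussian law. By data processing and convexity, $\kl\le\Ent(\cS)$.

(iii) The relative entropy of the law of $(\cA_i,g_i)_i$ with respect to the product of its marginals is $\sum\Ent(\cA_i\mid g_i)-\Ent((\cA_i)_i\mid(g_i)_i)\le\sum\Ent(\cA_i)$. Apply to each $V_i$, independently, an optimal kernel towards the Gaussian law. The result $Z$ has $\kl(Z)\le\sum\Ent(\cA_i)$ by data processing, and $\E|V-Z|^2=\sum\ws(V_i)$.

(iv) Couple $Z$ optimally with $V$, conditionally independently of $Z'$. The law $Q$ of $Z'$ given $(V,Z)$ satisfies $\E\kl(Q)\le\Ent(\cS)$. Write $\tV_i=\sqrt{1-\sigma_i^2}\,Z_i+\sigma_i(Z'_i+v_i)$, where $|v|\le|V-Z|/\sigma$. Replacing $Z'+v$ by an independent standard Gaussian vector would make $\tV$ standard Gaussian. Hence, if $q$ is the mean of $Q$,
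\[
\kl(\tV)\le\E\big[\kl(Q)+v\cdot q+|v|^2/2\big].
\]
We conclude using $|q|^2\le2\kl(Q)$.
\end{proof}

\section{Transfer matrices}\label{sec:transfer}

\subsection{Setting}

Fix $a>0$, small in terms of $\delta$, with $4a\le\inf_\J\g^2$. By Borel--Cantelli there is a smallest $n_0$ such that $|\xi_n|\le n^{1/2-a}$ for all $n>n_0$. Partition the probability space according to $n_0$ and to the integer parts of $|\xi_n|$ and $\sup_\J\|T_n\|$ for $n\le n_0$. These are countably many product events. A mixture of couplings with $G$ is a coupling with $G$, so we may condition on one of them. Then the $\xi_n$ are still independent, and
\[
\|T_n\|\le C,\qquad|\xi_n|\le Cn^{1/2-a},\qquad\E|\xi_n|^{2+a}\le C,\qquad|\E\xi_n|\le Cn^{-1/2-a}.
\]
The covariance of $\xi_n$ is within $Cn^{-a}$ of that of a standard complex or real Gaussian.

Write $T_n=\Id+A_n+B_n$, where $A_n$ is the part linear in $\xi_n$. Let $\kappa=\g^2/2$ in the unitary case and $\kappa=0$ otherwise. For $p\ge2$,
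\begin{equation}\label{eq:step}
\begin{gathered}
\E\|A_n\|^p+\E\|B_n\|^p\le C_p/n,\qquad \E\|B_n\|^2\le Cn^{-1-2a},\\
\|\E A_n\|+\|\E B_n-(\kappa/n)\Id\|\le Cn^{-1-a}.
\end{gathered}
\end{equation}
A circular ensemble is obtained from independent standard complex Gaussians $g_n$ by
\begin{equation}\label{eq:fromg}
\alpha_{n-1}=-\frac{g_n}{|g_n|}\big(1-e^{-\g^2|g_n|^2/n}\big)^{1/2}.
\end{equation}
It satisfies \eqref{eq:step} for $n$ large in terms of $p$, and $\E\|T_n\|^2<\infty$ for all $n$ since $\g<1$. Hence the results of this section, and the $L^2$ bound of Lemma \ref{lem:tail}, also hold for it at large times, with the same proofs.

Let $\cF_n$ be generated by $\xi_1,\dots,\xi_n$. We fix a closed arc $J'\subset\J$, equal to $\T$ in the unitary case. Except in Lemma \ref{lem:octave}, the angles lie in $J'$ and constants may depend on $J'$.

\subsection{Angular deviations}

Suppose that a random matrix satisfies $\|\E P-\Id\|+\E\|P-\Id\|^2+\E\|P-\Id\|^p\le\tau$. Taylor's formula gives $\E|Pz|^p\le(1+C_p\tau)|z|^p$. Therefore, uniformly on $\J$,
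\begin{equation}\label{eq:moments}
\E\|T_{m,2m}(x)\|^p\le C_p,\qquad \E\|T_{m,2m}(x)-T_{m,2m}(y)\|^p\le C_p(m|x-y|)^p .
\end{equation}
For the second bound, use the block triangular matrices with diagonal blocks $T_n(x),T_n(y)$ and corner $(T_n(x)-T_n(y))/(m|x-y|)$. We will often use that maps of determinant one satisfy $\|T^{-1}\|=\|T\|$, and hence
\begin{equation}\label{eq:loglip}
\big|\log|Tz|-\log|T'z|\big|\le\|T-T'\|\max(\|T\|,\|T'\|).
\end{equation}
For an arc $W$, let $o_n(W)=1\wedge\sup_{x\in W}|u_n(x)/u_n(x_W)-1|$.

\begin{lemma}\label{lem:poly}
Let $N=2^k$ be large. On an event $\Omega_N$ of probability at least $1-N^{-10}$, the following holds for all $\sqrt N\le n\le N^2$. We have $|\log w_n|\le Ck$ on $J'$. Moreover, if $K\subset J'$ is the triple of a dyadic arc of length $2\pi/n$, then:
\begin{enumerate}[label=(\roman*)]
\item there is a polynomial $P$, in a deterministic list of size $e^{Ck^2}$, with $|P/u_n-1|\le N^{-10}$ on $K$;
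\item $\sum_Wo_n(W)\le Ck^2$ for every family of at most $N$ disjoint arcs $W\subset K$.
\end{enumerate}
\end{lemma}

\begin{proof}
The entries of the real matrix $T_{0,n}(x)$ are analytic in $x$. The argument above gives $\E\|T_{0,n}(x)\|^2\le n^C$ for complex $x$ within $100/n$ of $J'$. By subharmonicity and Markov's inequality, with the stated probability $\|T_{0,n}\|\le N^C$ within $50/n$ of $J'$. In particular $N^{-C}\le|u_n|\le N^C$ on $J'$.

For (i), take the Taylor polynomial of degree $Ck$ in the variable $(x-x_K)/|K|$, and round its coefficients to precision $N^{-C}$. For (ii), it suffices to bound the total variation of $\log P$ on $K$ by $Ck^2$. Each root contributes at most $\pi$ to the variation of $\arg P$. The function $\log|P|$ has $O(k)$ intervals of monotonicity, and it is $O(k)$ in absolute value.
\end{proof}

\subsection{Comparison with circular ensembles}

The following is a quantitative version, for many windows at once, of the diffusion approximations in \cite{KS,KVV}.

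\begin{lemma}\label{lem:octave}
Let $m$ be large, and consider finitely many disjoint arcs $W\subset\J$ of total length at most $m^{-a}$. Then $(\xi_n)_{m<n\le2m}$ can be coupled with independent circular ensembles $T^W$ of parameters $\g(x_W)$, and with random angles $\varphi_W$, so that for $x\in W$,
\[
\E\big\|T_{m,2m}(x)-e^{i\varphi_W}T^W_{m,2m}(x)\big\|^2\le C\big(1+m\dist(x,\partial W)\big)^{-c}.
\]
\end{lemma}

\begin{proof}
\begin{enumerate}[wide]
\item Arcs shorter than $1/m$ can be ignored. Put $\hat\xi(\theta)=m^{-1/2}\sum\xi_ne^{in\theta}$ for $\theta\in(2\pi/m)\mathbb Z$. Keep the frequencies lying in the arcs and, in the Schr\"odinger case, also those in $[0,m^{-1/2}]$. There are $O(m^{1-a})$ of them. The real and imaginary parts of the corresponding $\hat\xi(\theta)$ are orthogonal linear forms; for real $\xi$ this uses $\theta\in[0,\pi)$. After standardizing the $\xi_n$, which costs $O(m^{-a})$ in each direction, Lemma \ref{lem:clt} applies with $r=Cm^{-a}$.

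For each $W$, complete the Gaussian coefficients with $\theta\in W$ by new independent ones, and invert the Fourier transform. This gives i.i.d.\ standard complex Gaussians $g_n^W$. The frequencies near zero give, in the same way, i.i.d.\ real Gaussians $g_n^0$. All these sequences are independent.

Let $\Delta=m\dist(x,\partial W)$, which we may assume large, and let $b\subset(m,2m]$ be an interval. Then $\sum_{n\in b}n^{-1/2}\xi_ne^{inx}=\sum c_\theta\hat\xi(\theta)$ with $\sum|c_\theta|^2\le1$. Summation by parts gives $|c_\theta|\le C/(m|x-\theta|)$. Treating $\theta\in W$ and $\theta\notin W$ separately, we get
\[
\E\Big|\sum_{n\in b}n^{-1/2}(\xi_n-g_n^W)e^{inx}\Big|^2\le C(m^{-c}+\Delta^{-1}).
\]
The same bound holds for $g^0$ at frequency zero.

\item In the unitary case, let $T_n'$ be the step given by \eqref{eq:fromg} from $g_n^W$. In the Schr\"odinger case, use $ig_n^W$ instead, and follow the step by the rotation $\exp(-i\g(x_W)g_n^0/\sqrt n)$. In both cases $T'_n$ satisfies \eqref{eq:step} with the same $\kappa$ as $T_n$. Its linear part $A_n'$ satisfies
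\[
\E\Big\|\sum_{n\in b}(A_n-A_n')\Big\|^2\le C\tau^4,
\]
where $\tau\asymp\Delta^{-c}$ is a power of two with $\tau\ge m^{-a}$.

Cut $(m,2m]$ into $1/\tau$ equal blocks $b=(t,t+\tau m]$. Let $P_b$ be the product of the $T_n$ over $b$, and let $Q_b=\Id+\sum_{n\in b}(A_n+(\kappa/n)\Id)$. Then
\[
P_b-Q_b=\sum_{n\in b}\big(B_n-(\kappa/n)\Id\big)+\sum_{n\in b}(T_n-\Id)(T_{t,n-1}-\Id).
\]
By \eqref{eq:step}, this has mean $O(\tau^2)$ and second moment $O(\tau^2)$. Let $d_l$ be the mean squared Hilbert--Schmidt distance between the products of the first $l$ factors $P_b$ and $Q_b$. Independence of the blocks gives $d_{l+1}\le(1+C\tau)d_l+C\tau^2$, so $d_{1/\tau}\le C\tau$. The same holds for $T'$.

The partial products of the $Q_b$ and of the $Q'_b$ are bounded in $L^4$. By telescoping and H\"older's inequality, the two full products differ by $O(\tau^{-1}\tau^2)$ in $L^1$. Hence $\E\|T_{m,2m}-T'_{m,2m}\|\le C\sqrt\tau$, and interpolation with \eqref{eq:moments} gives an $L^2$ bound.

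\item Finally, move all the rotations in $T'_{m,2m}$ to the left. This multiplies the Verblunsky coefficients by phases that depend only on $g^0$, so their joint law is unchanged.\qedhere
\end{enumerate}
\end{proof}

The lemma can be applied on consecutive intervals $(m,2m],(2m,4m],\dots$, conditionally on the past and with arcs chosen according to the past. Rotating the new coefficients by the angle accumulated so far does not change their conditional law. If $W$ is used from time $m$ to time $n>m$, telescoping gives
\begin{equation}\label{eq:chain}
\E\Big[\big\|T_{m,n}(x)-e^{i\varphi_W}T^W_{m,n}(x)\big\|^2\,\Big|\,\cF_m\Big]\le(n/m)^C\big(m\dist(x,\partial W)\big)^{-c}.
\end{equation}

\subsection{First- and second-order estimates}

\begin{lemma}\label{lem:r}
Let $r_m=w_{2m}/w_m$ and fix $p\in\R$. Conditionally on $\cF_m$, and uniformly in the values of $u_m$,
\begin{gather*}
\E\,r_m(x)^p=2^{\g(x)^2p(p-1)}+O(m^{-c}),\qquad \E\log r_m(x)=-\g(x)^2\log2+O(m^{-c}),\\
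|\Cov(\log r_m(x),\log r_m(y))|\le C(1+m|x-y|)^{-c}.
\end{gather*}
\end{lemma}

\begin{proof}
For a circular ensemble, $r_m$ is a product of independent factors distributed as $(1-|\alpha_{n-1}|^2)/|1-\alpha_{n-1}|^2$. Such a factor has $p$-th moment $1+p(p-1)\g^2/n+O(n^{-3/2})$, and its logarithm has mean $-\g^2/n$. In general, use \eqref{eq:moments} and Lemma \ref{lem:octave} with an arc of length $m^{-1/2}$ centered at $x$. For the covariance, use two arcs of length $m^{-1/2}\wedge|x-y|$ centered at $x$ and $y$.
\end{proof}

In particular,
\begin{equation}\label{eq:wp}
\E\big[(w_n(x)/w_m(x))^p\mid\cF_m\big]\le C_p(n/m)^{\g(x)^2p(p-1)}.
\end{equation}
For $\zeta\ne0$, consider the $\R$-linear map $R_{m,n}z=T_{m,n}(\zeta z)/T_{m,n}\zeta$. It fixes $1$. Computing its determinant gives
\begin{equation}\label{eq:triang}
\Im R_{m,n}z=\frac{|\zeta|^2}{|T_{m,n}\zeta|^2}\Im z,\qquad|\Re R_{m,n}z-\Re z|\le\|T_{m,n}\|^2|\Im z|.
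\end{equation}
By \eqref{eq:wp} with $p=1$, we have $\E|\Im R_{m,n}i|\le C$. Applying \eqref{eq:triang} from time $n$ to time $2n$, we see that each doubling of $n$ changes $\Re R_{m,n}i$ by $O(1)$ in $L^1$. Thus errors are hardly amplified \emph{on average}: for $q\in\C$,
\begin{equation}\label{eq:forget}
\E\Big[1\wedge\big|\log|T_{m,n}(\zeta(1+q))|-\log|T_{m,n}\zeta|\big|\Big]\le C(1\wedge|q|)\log(2n/m).
\end{equation}
Under the measure weighted by $w_n$ they are amplified at a polynomial rate. The next lemma uses $\g<1$ to control this.

\begin{lemma}\label{lem:tilt}
We have $\E\big[w_n(x)(\log w_n(x)-\log w_n(y))^2\big]\le C\log^2(2+n|x-y|)$.
\end{lemma}

\begin{proof}
Put $d=|x-y|$ and $q_m=u_m(y)/u_m(x)-1$. Let $m_*$ be the first power of two with $|q_m|>1$. Denote by $\Lambda_m$ variables that depend only on the steps in $(m,2m]$ and have bounded moments of all orders. For $m<m_*$, \eqref{eq:moments} and \eqref{eq:triang} give
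\[
|\Im q_{2m}|\le r_m(x)|\Im q_m|+\Lambda_mmd,\qquad|q_{2m}-q_m|\le\Lambda_m(|\Im q_m|+md).
\]
Choose $s\in(0,1)$ with $(1+s)\max_{J'}\g^2<1$, and let $\beta_m=\E[w_m(x)|\Im q_m|^s;\,m\le m_*]$. By Lemma \ref{lem:r},
\[
\beta_{2m}\le\big(2^{\g(x)^2s(1+s)}+O(m^{-c})\big)\beta_m+C(md)^s .
\]
Since $\beta_1\le Cd^s$, we obtain $\beta_m\le C(md)^s$.

By \eqref{eq:wp}, $\E[w_nF]\le C\E[w_mF]$ for $m\le n$ and every $\cF_m$-measurable $F\ge0$. Summing the increments of $q$ up to time $m\wedge m_*$, we get $\E[w_n(x)(1\wedge|q_m|)^s]\le C(md)^s$. Now
\[
|\log r_m(x)-\log r_m(y)|\le\Lambda_m\big(1\wedge(|q_m|+md)\big).
\]
So this difference has second moment at most $C(1\wedge md)^s$ under the weight $w_n(x)$. Minkowski's inequality completes the proof.
\end{proof}

\section{The spectral measure and its field}\label{sec:measure}

\subsection{The field}

Let $J$ be a dyadic arc whose closure is interior to $J'$. Let $\chi$ be a smooth cutoff supported in $J'$ and equal to one near $\bar J$. In the unitary case $J=\T$ and $\chi=1$. Put
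\[
h_n=\chi\,(\log w_n+\g^2\log n)/\g .
\]

\begin{lemma}\label{lem:tail}
The $h_n$ converge to a random distribution $X$. If $\|f\|_1\le C$ and $\|f\|_\infty\le CL$ with $1\le L\le n$, then for every $t>0$,
\[
\E\big[\langle X-h_n,f\rangle^2\mid\cF_n\big]\le C(L/n)^c,\qquad\E\big[e^{t|\langle X-h_n,f\rangle|}\mid\cF_n\big]\le C_t .
\]
\end{lemma}

\begin{proof}
Let $\tau_m=\langle h_{2m}-h_m,f\rangle$. Lemma \ref{lem:r} gives $\E[\tau_m^2\mid\cF_m]\le C(L/m)^c$. This yields the first bound. Applied to the characters of $\T$, it also yields convergence in the Sobolev space $H^{-1}$, in mean square.

By Jensen's inequality and \eqref{eq:moments}, all conditional exponential moments of $|\tau_m|$ are bounded. By Cauchy--Schwarz, $\E[e^{t|\tau_m|}\mid\cF_m]\le1+C_t(L/m)^{c/2}$. The product of these bounds over $m\ge n$ is bounded.
\end{proof}

\subsection{Comparing the measures with their fields}

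Let $\mu_n$ be the spectral measure obtained by setting $\xi_l=0$ for $l>n$. It is a probability measure with the same moments as $\mu$ up to order $n$, and it converges weakly to $\mu$. On $\J$ it has density $w_n/2\pi$ in the unitary case and $\pi^{-1}\sin^2(x/2)\,w_n$ in the Schr\"odinger case. These are the Bernstein--Szeg\H{o} and Jost formulas; see \cite[Chapters 2 and 3]{Simon}. Define
\[
p_n(y)=\frac1n+\int_{J'}\frac{n\,w_n(x)}{(1+n|x-y|)^2}\,dx .
\]
This function changes by a bounded factor over distances $O(1/n)$, and $\int_Jp_n\le C$. For $y\in J$,
\begin{equation}\label{eq:fejer}
n\,\mu([y-10/n,y+10/n])\le Cp_n(y).
\end{equation}
To see this, integrate a Fej\'er kernel of order $n$ against $\mu$ and $\mu_n$. In the Schr\"odinger case, use the symmetrized kernel in the variable $\arccos(E/L)$, where $L$ exceeds the norms of all the operators involved. This kernel is a polynomial in $E$.

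For a measure $\nu$ and a distribution $F$, set
\[
b_n^\nu(y)=n\,\nu([y-1/n,y+1/n]),\qquad\cE_n^F=\exp(\g\,\rho_n*F-\g^2\log n).
\]
For sequences of nonnegative random functions, write $f_n\lhd g_n$ if
\[
\lim_{L\to\infty}\limsup_{n\to\infty}\E\int_J(f_n-Lg_n)_+=0 .
\]
This relation is transitive.

\begin{prop}\label{prop:contig}
We have $b_n^\mu\lhd\cE_n^X\lhd\rho_n*w_n$ and $b_n^M\lhd\cE_n^G\lhd b_n^M$.
\end{prop}

\begin{proof}
\begin{enumerate}[wide]
\item Since $\g$ is smooth and $|\log w_n|\le Cn$, we have on $J$
\[
\log\cE_n^X=\rho_n*\log w_n+\g\tau+O(1),\qquad\tau=\rho_n*(X-h_n).
\]
By Jensen's inequality, $\cE_n^X\le Ce^{\g\tau}\rho_n*w_n$. Lemma \ref{lem:tail} and $\E w_n\le C$ then give $\cE_n^X\lhd\rho_n*w_n$.

Lemmas \ref{lem:tilt} and \ref{lem:tail} also give
\[
\E\big[w_n(x)\,|\log w_n(x)-\log\cE_n^X(y)|\big]\le C\log(2+n|x-y|).
\]
By Markov's inequality, $\E(p_n(y)-L\cE_n^X(y))_+\le1/n+C/\log L$ for large $L$. With \eqref{eq:fejer}, this shows $b_n^\mu\lhd\cE_n^X$.

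\item Fix $y$. On $|z-y|\le1/n$ consider the field $\Gamma(z)=\g(z)G(z)-\g(y)\rho_n*G(y)$. Its covariance is $-2\g(z)\g(z')\log(n|z-z'|)+O(1)$, and its covariance with $\rho_n*G(y)$ is $O(1)$. Up to bounded factors, the ratio $Q=b_n^M(y)/\cE_n^G(y)$ is $n$ times the mass of the chaos of $\Gamma$. By the Cameron--Martin formula, this remains true after weighting the probability by $\cE_n^G(y)^q$, for $1\le q\le2$.

A chaos with constant parameter $\g<1$ has finite moments of every order $p<1/\g^2$, including negative ones. By Kahane's convexity inequality (see \cite[Chapter 3]{BP} for both facts),
\begin{equation}\label{eq:gmc}
\E\big[\cE_n^G(y)^q\,Q^p\big]\le Cn^{\g(y)^2q(q-1)}\qquad\text{for each }p<1/\max\nolimits_{J'}\g^2 .
\end{equation}
Take $q=1$. A value $p>1$ gives $b_n^M\lhd\cE_n^G$, and $p=-1$ gives $\cE_n^G\lhd b_n^M$.\qedhere
\end{enumerate}
\end{proof}

\subsection{Typical angles}\label{sec:typical}

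Fix $\eps>0$, sufficiently small in terms of $J'$. Assume that $J$ is so short that $|\g-\g_J|\le\eps^6$ on $J$, where $\g_J=\g(x_J)$. Put $D=1-\g_J^2$. Let $I_j(x)$ be the arc of level $j$ containing $x$.

\begin{lemma}\label{lem:typical}
Almost surely, the following holds.
\begin{enumerate}[label=(\roman*)]
\item For $\nu\in\{\mu,M\}$ and $\nu$-almost every $x\in J$, we have $\nu(I_j(x))\le2^{-(D-3\eps^6)j}$ for all large $j$.
\item For $\mu$-almost every $x\in J$, we have $p_{2^j}(x_{I_j(x)})\ge2^{(\g_J^2-5\eps^6)j}$ for all large $j$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $n=2^j$ and $s=\eps^6/2$. We show that the expected mass of the offending arcs is summable in $j$.

By \eqref{eq:wp} and Jensen's inequality, $\E p_n(y)^{1+s}\le Cn^{\g(y)^2s(1+s)}$. By \eqref{eq:gmc}, $b_n^M$ satisfies the same bound. Using \eqref{eq:fejer}, the expected mass in (i) is at most $Cn^{s^2-s\eps^6}$.

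In (ii), the mass is at most $C\int_Jp_n\mathbf 1\{p_n\le Cn^{\g_J^2-5\eps^6}\}$. In the definition of $p_n(y)$ we may keep only $|x-y|\le j^2/n$, at an expected cost $C/j^2$. For such $x$, and on the event in the indicator,
\[
\rho_n*w_n(x)\le Cj^4p_n(y)\le n^{\g(x)^2-2\eps^6}.
\]
By Jensen's inequality, either $w_n(x)\le n^{\g(x)^2-\eps^6}$, or $\log w_n(x)-\rho_n*\log w_n(x)\ge\eps^6\log n$. Under the weight $w_n(x)$, the first event has mass at most $Cn^{s^2-s\eps^6}$, by \eqref{eq:wp} with $p=1-s$. The second has mass $O(j^{-2})$, by Lemma \ref{lem:tilt}.
\end{proof}

\section{The coupling}\label{sec:coupling}

\subsection{Selecting vertices of the tree}

Partition $\J$ into countably many dyadic arcs $J$ as in Section \ref{sec:typical}, which we call \emph{pieces} and enumerate. To do so, first take dyadic arcs with closure in $\J$, choose $J'$ and $\eps$ for each, and then subdivide. In the unitary case there is a single piece. Each piece has its own $\eps$, $D$, $h_n$ and $X$.

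Take independent standard Gaussians $Z_I^0,Z_I^1$ for all dyadic arcs $I$, and include them in every $\cF_n$. For $I$ of level $j$, let
\[
n_j=2^{(1+\eps^4)j},\qquad X_I=\langle X,f_I\rangle,\qquad Y_I=\langle h_{n_j},f_I\rangle,\qquad\sigma_j=(j+1)^{-2}.
\]
We now make the following definitions for the arcs $I\subset J$, by induction on their level $j$. We set $U_i=\emptyset$ when $i$ is below the level of $J$.
\begin{itemize}
\item $I$ is \emph{selected} if $j\ge10$ and $I\subset U_i$ for all $i\in[j/2,(1-\eps^5)j]$.
\item $V_I=Y_I$ if $I$ is selected, and $V_I=Z_I^0$ otherwise. Moreover $\tV_I=\sqrt{1-\sigma_j^2}\,V_I+\sigma_jZ_I^1$.
\item $(Z_I^J)$ is the Gaussian sequence obtained from $(\tV_I)_{I\subset J}$, ordered by level, by Lemma \ref{lem:ent}(i). The conditional laws are continuous thanks to $Z_I^1$.
\item $I$ is \emph{marked} if
\begin{equation}\label{eq:mark}
p_{2^j}(x_I)\ge2^{(\g_J^2-5\eps^6)j}\qquad\text{or}\qquad\sum_{I'\subset J,\ \operatorname{level}(I')<j}Z_{I'}^Je_{I'}(x_I)\ge2(\g_J-2\eps^6)j\log2 .
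\end{equation}
\item $U_j$ is the union of the marked arcs of level $j$ and their neighbors, provided that there are at most $2^{(D+6\eps^6)j}$ marked arcs. Otherwise $U_j=\emptyset$.
\end{itemize}

The first kind of mark is meant to follow $\mu$, and the second to follow $M$. There are at most $C2^{(D+5\eps^6)j}$ marks of the first kind. By \eqref{eq:var}, the expected number of the second kind is at most $C2^{(D+4\eps^6)j}$. So almost surely the proviso holds for all large $j$.

The set $U_j$, and the selection at level $j$, are $\cF_{n_j}$-measurable. The selected arcs of level $j$ are exactly the descendants of a list of at most
\begin{equation}\label{eq:list}
C2^{(D+6\eps^6)(1-\eps^5)j}
\end{equation}
arcs of level $(1-\eps^5)j$. In particular there are at most $C2^{(D+2\eps^5)j}$ of them. Put $D'=D(1-\eps^5/2)$. By Lemma \ref{lem:tail},
\begin{equation}\label{eq:XY}
\E\sum_{I\text{ selected, of level }j}(X_I-Y_I)^2\le C2^{(D+2\eps^5-c\eps^4)j}\le C2^{D'j}.
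\end{equation}

\subsection{The main estimate}

\begin{prop}\label{prop:main}
There are constants $C_J$ with the following property. Take finitely many pieces $J$ and integers $k_J$. Let $\cT$ be the set of dyadic arcs $I\subset J$ of level at most $k_J$, over all these pieces, and let $\cS\subset\cT$ be the set of selected ones. Then
\[
\ws\big((V_I)_{I\in\cT}\big)+\Ent(\cS)\le\sum_JC_J2^{D'_Jk_J}.
\]
\end{prop}

The point is that $D'<D$: the total error is much smaller than the number of arcs which carry the measures.

\begin{proof}
In a given piece, write $k=k_J$ and $N=2^k$. Call a quantity \emph{negligible} if it is at most $C_JN^{D'}$. If $k$ is below a threshold depending on $J$, we replace all the $V_I$ of this piece by $Z_I^0$, at a negligible cost. So we may assume that $k$ is large, and larger than the index of $J$ in the enumeration. There are $O(N)$ coefficients, each with $L^4$ norm $O(k)$. Hence the complement of $\Omega_N$ contributes negligibly to all errors, for our model and for the circular ensembles below.

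We will use the following bound. If $\cA$ is a random subset of a fixed set of size $e^{Ck^2}$, then
\begin{equation}\label{eq:code}
\Ent(\cA)\le Ck^2\,\E|\cA|+1/N .
\end{equation}
This is Gibbs' inequality, applied with independent Bernoulli variables of parameter $e^{-Ck^2}/2N$. Together with \eqref{eq:list}, it shows that each piece contributes negligibly to $\Ent(\cS)$.

\begin{enumerate}[wide]
\item \emph{Windows.} Take a grid of mesh $N^{\eps^3-1}$, and call \emph{windows} its cells contained in $J$. Say that $I$ \emph{belongs} to the window $W$ if its level lies in $[(1-\eps^4/2)k,k]$, if $I\subset W$, and if $\dist(I,\partial W)\ge N^{\eps^3/2-1}$. At most $CN^{\eps^3}$ arcs belong to each window. By averaging over translations, we can fix the grid so that the expected number of selected arcs belonging to no window is at most
\[
C\big(N^{(D+2\eps^5)(1-\eps^4/2)}+N^{D+2\eps^5-\eps^3/2}+N^{\eps^3}\big).
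\]
At level $j$, we have $|Y_I|\le Cj$ on $\Omega_{2^j}$. So replacing $V_I$ by $Z_I^0$, for all the arcs belonging to no window, has a negligible cost.

Let $V_W$ be the vector of the $V_I$ belonging to $W$. Note that a selected arc belonging to a window lies in $U_i$ for all $i\in[k/2,(1-\eps^4)k]$.

\item \emph{Each window is nearly Gaussian.} Fix $W$, and put $m_0=N^{1-\eps^2}$ and $n=N^{1+\eps}$. We construct a circular ensemble of parameter $\g(x_W)$, whose quantities carry a prime. Up to time $m_0$ and after time $n$, its coefficients are independent of everything else. In between, we use \eqref{eq:chain} with the single arc of length $N^{-1/2}$ centered at $x_W$. We then conjugate its steps in $(m_0,n]$ by the rotation that aligns $u'_{m_0}(x_W)$ with $u_{m_0}(x_W)$. The result is a circular ensemble independent of $\cF_{m_0}$, and in particular of $Z^0$. Let $Z_I^W$ be its Gaussian coefficients \eqref{eq:gauss}.

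For $x\in W$, put
\[
\phi(x)=\log\frac{w_n(x)}{w_{m_0}(x_W)}-\log\frac{w'_n(x)}{w'_{m_0}(x_W)} .
\]
In each model, use \eqref{eq:forget} to replace the position at time $m_0$ and angle $x$ by the position at angle $x_W$. Then compare the two models by \eqref{eq:chain} and \eqref{eq:loglip}. This gives
\[
\E\big[1\wedge|\phi(x)|\mid\cF_{m_0}\big]\le Ck\big(o_{m_0}(W)+\E o'_{m_0}(W)\big)+N^{C\eps-c}.
\]
Now let $I$ belong to $W$. The function $f_I$ has mean zero and bounded $L^1$ norm, and it is $O(N^{-10})$ outside $W$. On the events $\Omega_N$, we have $|\phi|\le Ck$, and $h_n-h'_n$ equals $\phi/\g(x_W)$ on $W$ up to a constant and an error $O(k|W|)$. Use Lemma \ref{lem:tail} for the times after $n$. Then the conditional second moment of $X_I-Z_I^W$ given $\cF_{m_0}$, restricted to these events, is at most
\[
Ck^3\big(o_{m_0}(W)+\E o'_{m_0}(W)\big)+CN^{-c\eps}.
\]

We only need to sum this over the windows that meet $U_{(1-\eps^2-2\eps^4)k}$. This set is $\cF_{m_0}$-measurable, and it consists of at most $CN^{D-D\eps^2+3\eps^4}$ dyadic arcs of length $2\pi/m_0$. Each of them meets $O(N^{\eps^2})$ windows. Over these windows, the $o_{m_0}(W)$ add up to $O(k^2)$ by Lemma \ref{lem:poly}(ii). So do the $\E o'_{m_0}(W)$, since the same lemma and rotation invariance give $\E o'_{m_0}(W)\le Ck^2m_0|W|$. The total is at most
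\[
CN^{D-D\eps^2+3\eps^4}\,N^{\eps^3}\,\big(k^5+N^{\eps^2-c\eps}\big),
\]
which is negligible.

Let $\cS_W$ be the set of selected arcs belonging to $W$. By \eqref{eq:list} and \eqref{eq:code}, $\sum_W\Ent(\cS_W)$ is negligible. Now \eqref{eq:XY} and Lemma \ref{lem:ent}(ii), applied to $Z^W$ and $Z^0$, show that $\sum_W\ws(V_W)$ is negligible.

\item \emph{The windows are nearly independent.} We now build a new coupling, for all windows of all pieces together. Put $m=N^{1-\eps^4}$. Call a window \emph{active} if it meets the $\cF_m$-measurable set $U=U_{(1-3\eps^4)k}$. The active windows of a piece have total length at most $CN^{2\eps^3-\g_J^2}$.

On each interval $(t,2t]$, apply Lemma \ref{lem:octave} to the active windows of all pieces with $m\le t<n_k$. Such a piece contributes a length at most $t^{-2a}$, and its index is at most $k\le2\log_2t$. So the total length is at most $t^{-a}$, as required. Give the other windows new independent coefficients. Each window then carries a circular ensemble $T^W$ on the times $(m,n_k]$. At each step, the conditional law of the new coefficients given the past is a fixed product law. Therefore the variables
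\[
g_W=\big(T^W,\ (Z_I^0)_{I\text{ belongs to }W}\big)
\]
are independent of each other and of the remaining $Z_I^0$.

Let $\cA_W$ record $\cS_W$, the arcs of length $2\pi/m$ in $U_{(1-\eps^4)k}$ that meet $W$, and for each such arc the polynomial $P$ approximating $u_m$ in Lemma \ref{lem:poly}(i). We take the first suitable polynomial in the list, and $P=1$ if there is none. There are at most $CN^{(D+6\eps^6)(1-\eps^4)}$ such arcs in all. By \eqref{eq:code}, $\sum_W\Ent(\cA_W)$ is negligible.

For $I\in\cS_W$ of level $j$, define $V_I^*$ like $Y_I$, with three changes. Integrate only over the $1/m$-neighborhood of $I$, replace $u_{n_j}(x)$ by $T^W_{m,n_j}(x)P(x)$, and project the result onto $[-k^2,k^2]$. For the other arcs belonging to $W$, let $V_I^*=Z_I^0$. Then $V_W^*$ is a function of $(\cA_W,g_W)$.

The arcs of $\cS_W$ lie in $U$, which contains at most $CN^{D+4\eps^4}$ arcs of $\cT$. At the angles involved, $m\dist(x,\partial W)\ge N^{\eps^3/4}$. By \eqref{eq:chain} and \eqref{eq:loglip},
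\[
\E\sum_W|V_W-V_W^*|^2\le k^CN^{D+4\eps^4}N^{C\eps^4-c\eps^3}+C,
\]
which is negligible.

\item \emph{Conclusion.} By steps 2 and 3, $\sum_W\ws(V_W^*)$ is negligible. Apply Lemma \ref{lem:ent}(iii) to the vectors $V_W^*$, with the remaining $Z_I^0$ as one more block. The result follows.\qedhere
\end{enumerate}
\end{proof}

\subsection{End of the proof}

\begin{proof}[Proof of Theorem \ref{th:main}]
\begin{enumerate}[wide]
\item \emph{Construction of $G$.} Choose numbers $t_J\ge1/D'_J$ with $\sum_J(1+C_J)2^{-t_J}\le1$. Order all the dyadic arcs contained in the pieces by increasing value of $D'_J\operatorname{level}(I)+t_J$. The arcs for which this value is at most $s$ form a set $\cT$ as in Proposition \ref{prop:main}, with $k_J\le s^2$. The vector $(V_I)_{I\in\cT}$ is a function of $(\xi,Z^0)$ and $\cS$. By Lemma \ref{lem:ent}(iv),
\[
\kl\big((\tV_I)_{I\in\cT}\big)\le Cs^82^s .
\]
Let $(Z_I)$ be the Gaussian sequence given by Lemma \ref{lem:ent}(i) in this order. Complete it with independent Gaussians for the other dyadic arcs, and set $G=\sum Z_Ie_I$. The same argument applies to $Z^J$. Hence, for each piece and every $k\ge1$,
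\begin{equation}\label{eq:close}
\E\sum_{I\subset J,\ \operatorname{level}(I)\le k}\Big((\tV_I-Z_I)^2+(\tV_I-Z_I^J)^2\Big)\le C_Jk^82^{D'k}.
\end{equation}

\item \emph{Typical points avoid the errors.} Fix a piece $J$. Its endpoints are almost surely not atoms of $\mu$ or $M$, since $\E b_n^\mu$ and $\E b_n^M$ are bounded. We use Lemmas \ref{lem:poly} and \ref{lem:tail}, Gaussian tails and Borel--Cantelli. Almost surely, for large $j$, all the $X_I,V_I,Z_I,Z_I^J$ of level $j$ are $O(j)$, and $|V_I-\tV_I|\le Cj^{-3/2}$.

Call an arc $I\subset J$ of level $j$ \emph{bad} if $|\tV_I-Z_I|+|\tV_I-Z_I^J|>j^{-2}$, or if it is selected and $|X_I-Y_I|>j^{-2}$. By \eqref{eq:XY} and \eqref{eq:close}, almost surely there are at most $2^{(D'+\eps^6)j}$ bad arcs for large $j$.

Say that $I$ is \emph{near} $x$ if $\dist(x,I)\le2^{-(1-\eps^6)j}$. The points near a bad arc of level $j$ lie in at most $C2^{(D'+2\eps^6)j}$ arcs of that level. We have $D'+2\eps^6<D-3\eps^6$. By Lemma \ref{lem:typical}(i) and Borel--Cantelli, $(\mu+M)$-almost every $x\in J$ is near only finitely many bad arcs.

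\item \emph{Typical points are selected.} For $\mu$-almost every $x$, the arc $I_j(x)$ is marked for all large $j$, by Lemma \ref{lem:typical}(ii). Let us check the same for $M$.

Under the measure $M(dx)\,d\P$, and given $x$, the $Z_I$ are independent Gaussians with variance one and means $\g(x)e_I(x)$; this is the Cameron--Martin description of the chaos \cite{Shamov}. By \eqref{eq:var}, for $M$-almost every $x$,
\[
\frac1j\sum_{\operatorname{level}(I)<j}Z_Ie_I(x_{I_j(x)})\longrightarrow2\g(x)\log2 .
\]
By step 2 and \eqref{eq:wavelet}, this sum differs from the one in \eqref{eq:mark} by a bounded amount. So $I_j(x)$ is marked for all large $j$.

It follows that, for $(\mu+M)$-almost every $x\in J$ and all large $j$, every arc of level $j$ near $x$ is selected and is not bad. For these arcs, $|X_I-Z_I|\le Cj^{-3/2}$.

\item \emph{The fields agree up to a bounded error.} For such an $x$, we claim that
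\[
\Theta(x):=\sup_n\sup_{|y-x|\le1/n}|\rho_n*(X-G)(y)|<\infty .
\]
Let $n=2^k$ and expand $\rho_n*(X-G)=\langle X,1\rangle+\sum(X_I-Z_I)\,\rho_n*e_I$. Consider first a large level $j\le(1+\eps^6/2)k$. The arcs near $x$ contribute $O(j^{-3/2})$, and the other arcs contribute $O(2^{-j})$ by \eqref{eq:wavelet}. For the higher levels, the smoothness of $\rho_n$ gives $\|\rho_n*e_I\|_\infty\le C_A2^{A(k-j)}$ for every $A$, so their total contribution is bounded. This proves the claim.

\item \emph{Conclusion.} Let $\nu\in\{\mu,M\}$, and let $K$ be a closed arc interior to $J$. For large $n$,
\[
\E\int_Kb_n^\nu\,\mathbf 1\{|\rho_n*(X-G)|>L\}\le C\,\E\nu\{x\in J:\Theta(x)>L\}.
\]
The right side tends to zero as $L\to\infty$. Hence, on $K$, the relations $b_n^\nu\lhd\cE_n^X$ and $b_n^\nu\lhd\cE_n^G$ are equivalent. Proposition \ref{prop:contig} now gives, on $K$,
\[
b_n^\mu\lhd\cE_n^G\lhd b_n^M\qquad\text{and}\qquad b_n^M\lhd\cE_n^X\lhd\rho_n*w_n .
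\]
As measures, $b_n^\nu$ converges to $2\nu$, and $\rho_n*w_n$ converges to $\mu$ times a positive smooth function. The mass of the positive part of a signed measure is lower semicontinuous under vague convergence on an open set. By Fatou's lemma, almost surely $\mu\ll M$ and $M\ll\mu$ in the interior of $K$. Countably many such arcs cover $\J$, apart from the endpoints of the pieces. The theorem follows.\qedhere
\end{enumerate}
\end{proof}

\begin{thebibliography}{99}

\bibitem{BG} M.~Basu Roy Chowdhury and S.~Ganguly. Invariance principle for the Gaussian multiplicative chaos via a high dimensional CLT with low rank increments. arXiv:2502.17412.

\bibitem{BP} N.~Berestycki and E.~Powell. \emph{Gaussian free field and Liouville quantum gravity}. arXiv:2404.16642.

\bibitem{Bonis} T.~Bonis. Stein's method for normal approximation in Wasserstein distances with application to the multivariate central limit theorem. \emph{Probab. Theory Related Fields} 178, 2020.

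\bibitem{CN} R.~Chhaibi and J.~Najnudel. On the circle, Gaussian multiplicative chaos and beta ensembles match exactly. arXiv:1904.00578.

\bibitem{GV} C.~Garban and V.~Vargas. Harmonic analysis of Gaussian multiplicative chaos on the circle. arXiv:2311.04027.

\bibitem{HKK} H.~Hu, Y.~H.~Kim and X.~Kriechbaum. Multiplicative chaos from random multiplicative functions. arXiv:2608.13687.

\bibitem{Kahane} J.-P.~Kahane. Sur le chaos multiplicatif. \emph{Ann. Sci. Math. Qu\'ebec} 9, 1985.

\bibitem{KN} R.~Killip and I.~Nenciu. Matrix models for circular ensembles. \emph{Int. Math. Res. Not.}, 2004.

\bibitem{KS} R.~Killip and M.~Stoiciu. Eigenvalue statistics for CMV matrices: from Poisson to clock via random matrix ensembles. \emph{Duke Math. J.} 146, 2009.

\bibitem{KK} Y.~H.~Kim and X.~Kriechbaum. Absolute continuity of non-Gaussian and Gaussian multiplicative chaos measures. arXiv:2410.19979.

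\bibitem{KLS} A.~Kiselev, Y.~Last and B.~Simon. Modified Pr\"ufer and EFGP transforms and the spectral analysis of one-dimensional Schr\"odinger operators. \emph{Comm. Math. Phys.} 194, 1998.

\bibitem{KVV} E.~Kritchevski, B.~Valk\'o and B.~Vir\'ag. The scaling limit of the critical one-dimensional random Schr\"odinger operator. \emph{Comm. Math. Phys.} 314, 2012.

\bibitem{LN} G.~Lambert and J.~Najnudel. Subcritical multiplicative chaos and the characteristic polynomial of the C$\beta$E. arXiv:2407.19817.

\bibitem{Meyer} Y.~Meyer. \emph{Wavelets and operators}. Cambridge University Press, 1992.

\bibitem{NV} R.~Normand and B.~Vir\'ag. Random walks veering left. arXiv:1212.6090.

\bibitem{Ornstein} D.~Ornstein. \emph{Ergodic theory, randomness, and dynamical systems}. Yale University Press, 1974.

\bibitem{OV} F.~Otto and C.~Villani. Generalization of an inequality by Talagrand and links with the logarithmic Sobolev inequality. \emph{J. Funct. Anal.} 173, 2000.

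\bibitem{SW} E.~Saksman and C.~Webb. The Riemann zeta function and Gaussian multiplicative chaos: statistics on the critical line. \emph{Ann. Probab.} 48, 2020.

\bibitem{Shamov} A.~Shamov. On Gaussian multiplicative chaos. \emph{J. Funct. Anal.} 270, 2016.

\bibitem{Simon} B.~Simon. \emph{Szeg\H{o}'s theorem and its descendants}. Princeton University Press, 2011.

\bibitem{Talagrand} M.~Talagrand. Transportation cost for Gaussian and other product measures. \emph{Geom. Funct. Anal.} 6, 1996.

\end{thebibliography}

\end{document}
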